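\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Y}{\mathbb Y}
\newcommand{\E}{\mathop{\mathbb E}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\bw}{\mathbf w}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\Nm}{\mathrm N}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{Maintheorem}{Theorem}
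\renewcommand{\theMaintheorem}{\Alph{Maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\title[Multiplicative functions over products of quadratic forms]{Averages of multiplicative functions over products of binary quadratic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the correlation of two bounded multiplicative functions along non-proportional irreducible binary quadratic forms vanishes as soon as one function is aperiodic with respect to its form. This was conjectured by Frantzikinakis, Klurman and Moreira. A second theorem allows any number of quadratic forms in the presence of a linear one. The consequences include:
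\begin{enumerate}[label=(\roman*)]
\item Chowla's conjecture for products of two quadratic forms, and for all products of linear and quadratic forms of odd total degree. For instance,
\[
\lim_{N\to\infty}\frac1{N^2}\sum_{1\le m,n\le N}\lambda(m^2+n^2)\lambda(m^2+2n^2)=0.
\]
\item An answer, for every binary form $P$ of degree at most five, to a question of Frantzikinakis and Host: $f(P(m,n))$ has a mean value for all completely multiplicative $f\colon\N\to[-1,1]$ exactly when $P$ has no irreducible factor of degree at least three.
\end{enumerate}
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Chowla's conjecture for binary forms}

Let $\Omega(n)$ count the prime factors of $n$ with multiplicity and let $\lambda(n)=(-1)^{\Omega(n)}$. All multiplicative functions in this paper have modulus at most $1$, and we extend them to $\Z$ by $f(-n)=f(n)$ and $f(0)=0$. A \emph{form} is a non-zero homogeneous polynomial in $\Z[m,n]$. Chowla's conjecture for forms (see \cite{Chowla,HelRed}) predicts that
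\begin{equation}\label{eq:chowla}
\lim_{N\to\infty}\E_{1\le m,n\le N}\lambda(P(m,n))=0
\end{equation}
unless $P$ is a constant multiple of a square. Here $\E$ denotes an average.

The conjecture is known in degree two \cite{HelThesis} and, by work of Helfgott \cite{HelRed,HelIrr}, in degree three. For products of linear forms it follows from the work of Green, Tao and Ziegler \cite{GT,GTZ}. Frantzikinakis and Host \cite{FH17}, and later Frantzikinakis, Klurman and Moreira \cite{FKM}, allowed one irreducible quadratic factor alongside the linear ones. They remove this factor with the orthogonality criterion of Daboussi and K\'atai \cite{Katai} in a quadratic field. With two quadratic factors that step makes no progress, since removing one factor doubles the other. It is pointed out in \cite{FKM} that \eqref{eq:chowla} was not known for any product of two irreducible quadratic forms.

\begin{Maintheorem}\label{thm:chowla}
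Let $P$ be a product of linear and quadratic forms which is not a constant multiple of a square. Suppose that some linear factor of $P$ has odd multiplicity, or that at most two irreducible quadratic factors do. Then \eqref{eq:chowla} holds.
\end{Maintheorem}

For example, Theorem~\ref{thm:chowla} applies to $(m^2+n^2)(m^2+2n^2)$, and to $n\prod_{j=1}^r(m^2+jn^2)$ for every $r$. The proof also gives the joint distribution of $\Omega$ along two forms.

\begin{corollary}\label{cor:omega}
Let $Q_1,Q_2$ be non-proportional irreducible quadratic forms. For all $a,b\in\N$, the pair $(\Omega(Q_1(m,n)),\Omega(Q_2(m,n)))$ is equidistributed in $\Z/a\Z\times\Z/b\Z$. For irrational $\alpha,\beta$, the pair $(\alpha\Omega(Q_1(m,n)),\beta\Omega(Q_2(m,n)))$ is equidistributed in $\R^2/\Z^2$.
\end{corollary}

For the single form $m^2+n^2$, see \cite[Theorem D]{DLMS}.

\subsection{A question of Frantzikinakis and Host}

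By Wirsing's theorem, every real multiplicative function bounded by $1$ has a mean value. Frantzikinakis and Host asked for a version along forms.

\begin{question}[\cite{FH16}]\label{q:FH}
Let $P$ be a form and let $f\colon\N\to[-1,1]$ be completely multiplicative. Must $\E_{1\le m,n\le N}f(P(m,n))$ converge as $N\to\infty$?
\end{question}

They proved convergence for products of linear forms. Donoso, Le, Moreira and Sun \cite{DLMS}, whose paper is the starting point of this one, proved it for $m^2+n^2$.

\begin{Maintheorem}\label{thm:FH}
Let $P$ be a form.
\begin{enumerate}[label=(\roman*)]
\item If $P$ is a product of linear forms and of powers of at most two irreducible quadratic forms, then the answer to Question~\ref{q:FH} is positive for every $f$.
\item If $P$ has an irreducible factor of degree at least three, then the answer is negative for some $f\colon\N\to\{0,1\}$.
\end{enumerate}
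\end{Maintheorem}

Every form of degree at most five falls under one of the two cases.

\subsection{The main theorems}

We use the notion of aperiodicity from \cite{FKM}.

\begin{definition}
Let $R$ be an irreducible form of degree one or two, and let $\mathcal P_R$ be the set of primes modulo which $R$ has a non-trivial zero. A multiplicative function $f$ is \emph{$R$-aperiodic} if
\[
\sum_{p\in\mathcal P_R}\frac{1-\Re\big(f(p)\overline{\chi(p)}p^{-it}\big)}p=\infty
\]
for every Dirichlet character $\chi$ and every $t\in\R$. For linear $R$ we just say that $f$ is \emph{aperiodic}.
\end{definition}

\begin{Maintheorem}\label{thm:main}
Let $Q_1,Q_2$ be non-proportional irreducible quadratic forms and let $f_1$ be a $Q_1$-aperiodic multiplicative function. For every Jordan measurable $\cD\subset\R^2$ and every residue class $a+q\Z^2$,
\[
\sum_{y\in N\cD\cap(a+q\Z^2)}f_1(Q_1(y))f_2(Q_2(y))=o(N^2),
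\]
uniformly over all multiplicative functions $f_2$.
\end{Maintheorem}

The forms may be definite or indefinite, and they may have the same splitting field. Theorem~\ref{thm:main} proves the Elliott-type conjecture \cite[Conjecture 2]{FKM}, on which several recurrence results in that paper are conditional. Its counterpart in one variable is the two-point Elliott conjecture, proved with logarithmic weights by Tao \cite{Tao} and, in a recent preprint, without them \cite{OAI1}.

When the aperiodic function is evaluated at a linear form, we can allow any number of quadratic forms, and the other functions need not be multiplicative.

\begin{Maintheorem}\label{thm:linear}
Let $L$ be a linear form and let $R_1,\dots,R_t$ be irreducible forms of degree one or two, none proportional to $L$. Let $f$ be an aperiodic multiplicative function. For every Jordan measurable $\cD\subset\R^2$ and every residue class $a+q\Z^2$,
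\[
\sum_{y\in N\cD\cap(a+q\Z^2)}f(L(y))\prod_{i=1}^tb_i(R_i(y))=o(N^2),
\]
uniformly over all functions $b_i\colon\Z\to\mathbb C$ bounded by $1$.
\end{Maintheorem}

Several of our tools come from earlier work. We insert prime divisors with the Tur\'an--Kubilius inequality, as in \cite{Katai,FH17,DLMS}. High powers of an operator built from divisibility by small primes were used by Helfgott and Radziwi\l\l{} \cite{HR}, and related moment arguments appear in \cite{OAI1,OAI2}. The pattern of showing that products of matrices spread out, and then applying a bound for an average over all matrices, goes back to Sarnak and Xue \cite{SX} and to Bourgain and Gamburd \cite{BG}. We treat major arcs adelically, as in \cite{KMT}. The main new point is that, when the number of factors is almost the number of available primes, \emph{reordering} the factors is enough to make the products spread out. The proof of Theorem~\ref{thm:linear} is separate. It combines the Gowers uniformity of $f$ \cite{FH17} with the union bound by which Chowla's conjecture implies Sarnak's \cite{Sarnak}.

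\subsection{Outline of the article}

Section~\ref{sec:background} collects facts about lattices, quadratic forms and aperiodic functions. Theorems~\ref{thm:main} and~\ref{thm:linear} are proved in Sections~\ref{sec:main} and~\ref{sec:linear}, and their consequences in Section~\ref{sec:applications}. Section~\ref{sec:open} describes what remains open. Appendix~\ref{app:estimates} has two auxiliary estimates, and Appendix~\ref{app:counter} proves Theorem~\ref{thm:FH}(ii).

\section{Background}\label{sec:background}

\subsection{Notation}

Let $V$ be the set of primitive vectors of $\Z^2$. Functions on $V$ are extended by zero to $\Q^2$. We write $\langle\cdot,\cdot\rangle$, $\|\cdot\|$ and $\|\cdot\|_1$ for the unnormalized inner product, $\ell^2$ norm and $\ell^1$ norm on $V$. The restriction of $F$ to $X\le|y|<2X$ is denoted by $[F]_X$.

For a rational $2\times2$ matrix $g$ of positive determinant, put
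\[
T_gF(y)=F(gy)\qquad(y\in V).
\]
Then $T_g^*=T_{g^{-1}}$, and $T_g^*T_h^*=T_{gh}^*$ if $g$ and $h$ are integral. The \emph{distortion} of $g$ is $\|g\|/\sqrt{\det g}$, where $\|g\|$ is the operator norm. It is submultiplicative and invariant under inversion. We write $\bar g$ for the adjugate of $g$, and $g\sim Z$ for $Z<\det g\le2Z$. A \emph{dyadic} number is a power of $2$.

\subsection{Lattices and test functions}

A \emph{lattice} is a subgroup $\Lambda\subset\Z^2$ of finite index, and a \emph{basis} of it is a matrix $g$ of positive determinant with $g\Z^2=\Lambda$. We use the following standard facts.

\begin{enumerate}[label=(L\arabic*)]
\item\label{L1} There are $\sigma(n)$ lattices of index $n$. Each $y\in V$ lies in exactly one of them, namely $\{v:n\mid\det(v,y)\}$.
\item\label{L2} A lattice has $O(\Delta^4)$ bases of distortion at most $\Delta$. If it has none, and its index is $n$, then it contains a non-zero vector of length $O(\sqrt n/\Delta)$.
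\item\label{L3} A lattice of index $n$ contains $O(1+X^2/n)$ pairwise non-proportional vectors of length at most $X$.
\item\label{L4} Let $\mathcal C$ be a convex subset of the disc $|y|\le X$, with $X\ge2$. A coset of a lattice of index $n$ and minimal length $\lambda_1$ has $\operatorname{area}(\mathcal C)/n+O(1+X/\lambda_1)$ points in $\mathcal C$. By M\"obius inversion, the corresponding count of points of $V$ has error $O(X\log X)$.
\end{enumerate}

A \emph{test function of modulus $q$} is the product of the indicator of a bounded convex set and the indicator of a class $a+q\Z^2$. Put $\|F\|_*=\sup_\psi|\langle F,\psi\rangle|$, where $\psi$ ranges over all test functions. The next lemma is a form of weak regularity \cite{FK}.

\begin{lemma}\label{lem:regularity}
Let $F\colon V\to\mathbb C$ be supported on an annulus $\cR=\{X'\le|y|<X\}$, and let $\theta>2\|F\|$. Then $F=F^\flat+F^\sharp$, where
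\[
\|F^\sharp\|\le\|F\|,\qquad\|F^\sharp\|_*\le\theta,\qquad F^\flat=1_\cR\sum_ic_i\psi_i,\qquad\sum_i|c_i|\le\|F\|^2/\theta,
\]
and the $\psi_i$ are test functions of modulus at most $4X\|F\|/\theta$.
\end{lemma}

\begin{proof}
Start with $F^\sharp=F$. While some $\psi$ satisfies $|\langle F^\sharp,\psi\rangle|>\theta$, subtract from $F^\sharp$ its orthogonal projection $c1_\cR\psi$ onto $1_\cR\psi$. This lowers $\|F^\sharp\|^2$ by at least $|c|\theta$, and $|c|\ge\theta/|\cR\cap V|$. So the process stops, with the stated bound on the coefficients. If $\psi$ is used and has modulus $q$, then $\theta<\|F\|(1+2X/q)$ by Cauchy--Schwarz.
\end{proof}

\subsection{Quadratic forms and matrices}\label{sec:forms}

To an irreducible form $Q=am^2+bmn+cn^2$ we attach
\[
J=\begin{pmatrix}-b&-2c\\2a&b\end{pmatrix},\qquad\cO=\Z[J],\qquad K=\Q[J].
\]
Since $J^2=b^2-4ac$, the ring $K$ is a quadratic field, and its norm is the determinant. From $\det(y,Jy)=2Q(y)$ we get
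\begin{equation}\label{eq:similitude}
Q(\gamma y)=\det(\gamma)\,Q(y)\qquad(\gamma\in K).
\end{equation}
If $u$ is a rational matrix outside $K$, then $uJ-Ju$ is non-zero and anticommutes with $J$. Its kernel is $J$-invariant and hence trivial. Thus
\begin{equation}\label{eq:commutator}
\det(uJ-Ju)\ne0\qquad(u\notin K).
\end{equation}
If $u$ is integral and has a common invariant line with $J$ modulo $p$, then $p$ divides this determinant.

For large $p$ and $j\in\{1,2\}$, the solutions of $p^j\mid Q(y)$ form a union of at most three lattices. Their non-zero vectors have length $\gg p^{j/2}$, so
\begin{equation}\label{eq:divisible}
\#\{0<|y|\le X:p^j\mid Q(y)\}\ll X^2/p^j.
\end{equation}

Now let $Q_1,Q_2$ be non-proportional, with associated objects $J_i,\cO_i,K_i$. Then $J_2\notin K_1$. Fix $q_0\in\N$. Every prime that splits completely in a suitable narrow ray class field of $K_i$ is the determinant of an element of $1+q_0\cO_i$. After multiplication by a unit, this element has bounded distortion. Apply Chebotarev's theorem to the compositum of these fields and assign the resulting primes alternately to $i=1,2$. This gives sets $\Gamma_i\subset1+q_0\cO_i$ such that:
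\begin{itemize}
\item the elements of $\Gamma_1\cup\Gamma_2$ have distortion $O(1)$;
\item their determinants are distinct primes, none dividing $\det(J_1J_2-J_2J_1)$;
\item $\#\{\gamma\in\Gamma_i:\gamma\sim Z\}\asymp Z/\log Z$ for all large $Z$.
\end{itemize}
We write $\Gamma_i[x,x']$ for the set of elements with determinant in $[x,x']$. For $\gamma\in\Gamma_i$, the kernel and image of $\gamma$ modulo $\det\gamma$ are $J_i$-invariant lines.

\subsection{Aperiodic functions}

We need Hal\'asz's theorem for ideals \cite{LR}: if $g$ is a multiplicative function on the ideals of a number field, $|g|\le1$, and $\sum_{\mathfrak p}(1-\Re g(\mathfrak p)\Nm\mathfrak p^{-it})/\Nm\mathfrak p=\infty$ for every $t\in\R$, then $\sum_{\Nm\mathfrak a\le x}g(\mathfrak a)=o(x)$.

\begin{lemma}\label{lem:halasz}
Let $Q$ be an irreducible quadratic form, let $f$ be $Q$-aperiodic, and let $F=f\circ Q$ on $V$. Then $\|[F]_X\|_*=o(X^2)$.
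\end{lemma}

\begin{proof}
Test functions of large modulus have small support. Convex sets can be approximated by unions of small squares, and primitivity is a congruence condition up to a set of small density. It therefore suffices to prove
\[
\sum_{y\equiv a\,(q)}\Psi(y/X)f(Q(y))=o(X^2)
\]
for a fixed class and a fixed continuous $\Psi$ with compact support in $\{Q\ne0\}$. By \eqref{eq:divisible}, we may assume that $f(p^j)=f(p)^j$ for all $p$ outside a finite set $S$.

Identify $\Q^2$ with $K$, in a $K$-linear way, so that $\Z^2$ consists of algebraic integers. Then $Q$ is a rational multiple $r$ of the norm, and our class is a union of classes of algebraic integers modulo some $q'\in\N$. Add the primes occurring in $r$ and $q'$ to $S$. Write $(y)=\mathfrak s\mathfrak a$, where $\mathfrak s$ is the part above $S$. Those $y$ with $\Nm\mathfrak s$ large have small density, so we may fix $\mathfrak s$. Then $f(Q(y))$ is a constant multiple of $f(\Nm\mathfrak a)$.

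The total weight of the generators of $\mathfrak s\mathfrak a$ is a fixed compactly supported continuous function on the id\`ele class group, evaluated at the class of $\mathfrak a$ translated by $X$. It can be uniformly approximated by finite combinations of functions $\psi(\mathfrak a)h(\Nm\mathfrak a/X^2)$, where $h\in C_c^\infty(0,\infty)$ and $\psi$ is a unitary Hecke character unramified outside $S$. By Hal\'asz's theorem and partial summation, we are done unless
\[
\sum_{\mathfrak p}\frac{1-\Re f(\Nm\mathfrak p)\overline{\psi(\mathfrak p)}}{\Nm\mathfrak p}<\infty
\]
for some unitary Hecke character $\psi$. In that case the same holds for the Galois conjugate $\psi'$ of $\psi$. The triangle inequality for pretentious distances gives $\sum_{\mathfrak p}(1-\Re\psi(\mathfrak p)\overline{\psi'(\mathfrak p)})/\Nm\mathfrak p<\infty$. So $L(s,\psi\overline{\psi'})$ has a pole at $1$, and $\psi=\psi'$. A Galois-invariant Hecke character of a quadratic field factors through the norm. Hence $\psi(\mathfrak p)=\chi(\Nm\mathfrak p)\Nm\mathfrak p^{it}$ for almost all $\mathfrak p$, contradicting the $Q$-aperiodicity of $f$.
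\end{proof}

Frantzikinakis and Host \cite[Theorem 2.5]{FH17} proved that $\|f\|_{U^s[N]}\to0$ for every $s\ge2$ when $f$ is aperiodic. Together with the generalized von Neumann inequality \cite[Proposition 7.1]{GT}, this gives the following statement.

\begin{theorem}[Frantzikinakis--Host]\label{thm:gowers}
Let $f$ be aperiodic, let $L,L_1,\dots,L_s$ be pairwise non-proportional linear forms, and let $b_1,\dots,b_s$ be bounded. For every square $\cD$ and every residue class,
\[
\sum_{x\in N\cD\cap(a+q\Z^2)}f(L(x))\prod_{j=1}^sb_j(L_j(x))=o(N^2).
\]
\end{theorem}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

Fix $Q_1,Q_2,q_0$ and the sets $\Gamma_i$ of Section~\ref{sec:forms}. Throughout, $N\to\infty$, and $f_2$ may depend on $N$. For finite $\cS\subset\Gamma_i$ put
\[
D_\cS=\sum_{\gamma\in\cS}f_i(\det\gamma)T_\gamma^*,\qquad
\omega_\cS(y)=\#\{\gamma\in\cS:y\in\gamma\Z^2\},\qquad
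\wt(\cS)=\sum_{\gamma\in\cS}\frac1{\det\gamma}.
\]
Choose positive constants $\vartheta,c,\kappa$, each sufficiently small in terms of the preceding ones, and put $\epsilon=\kappa^4$. Implied constants may depend on these unless we say otherwise. Constants in exponents, as in $N^{O(c)}$, do not.

Let $U$ be a fixed power of $\log\log N$ with exponent at least $2$. Let $k$ be the even integer nearest to $U^{1-\kappa}$, and put $M=U^k$. Then
\[
\log N=M^{o(1)},\qquad M=N^{o(1)}.
\]
We use primes of three sizes:
\[
\cA=\Gamma_1[U,U^{1+\epsilon}],\quad
\cB=\Gamma_2[U,U^{1+\epsilon}],\quad
\cM=\Gamma_1[M^\vartheta,M^{1/10}],\quad
\cL_i=\Gamma_i[N^\vartheta,N^{1/10}].
\]

Fix a smooth function $\Psi$ with compact support in $\{Q_1Q_2\ne0\}$. The abelian Lie group $(K_2\otimes\R)^\times$ acts simply transitively on $\{Q_2\ne0\}$. By Fourier inversion on this group, $\Psi(\gamma x/N)$ is an integral, against a fixed finite measure, of products of a unimodular function of $\gamma\in\Gamma_2$ and a unimodular function of $x$. We refer to this as \emph{separating variables}.

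Our first proposition plays the role of a minor arc estimate.

\begin{proposition}\label{prop:minor}
Let $B,G\colon V\to\mathbb C$. Suppose that $G(y)\ll1$ for $|y|\le N$, and that
\[
\|[B]_X\|\ll X,\qquad\|[B]_X\|_\infty\le N^{1/4},\qquad\|[B]_X\|_*\ll X^2N^{-c}
\]
for $N/M\le X\le N$. Then
\[
\sum_{y\in V}\Psi(y/N)\,(D_\cA D_\cM B)(y)\,(D_\cB G)(y)=o(N^2).
\]
\end{proposition}

Call $v=\sum c_i\psi_i$ \emph{structured} if the $\psi_i$ are test functions of modulus at most $N^{O(c)}$ and $\sum|c_i|\le N^{O(c)}$. We regard such a sum as a function on
\[
\Y=\R^2\times\prod_{\ell\le N^{\vartheta/2}}(\Z_\ell^2\setminus\ell\Z_\ell^2),
\]
where $\ell$ is prime. The convex condition refers to the real coordinate $y_\infty$, and the congruence to the other coordinates. The set $V$ embeds diagonally in $\Y$, and $\|v\|$ and $\|v\|_*$ refer to the restriction to $V$. Give $\Y$ the product of $6/\pi^2$ times Lebesgue measure and the invariant probability measures. By \ref{L4}, a structured $v$ supported in $|y_\infty|\le X$, where $2\le X\ll N$, satisfies
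\begin{equation}\label{eq:sampling}
\sum_{y\in V}v(y)=\int_\Y v+O\big(XN^{O(c)}\big).
\end{equation}

Products of two structured functions are structured. Each $\xi\in\Gamma_i$ with $\det\xi>N^{\vartheta/2}$ acts bijectively on $\Y$, and $v\circ\xi^{\pm1}$ is structured. For $\gamma\in\cA\cup\cM$ we define $T_\gamma^*v(y)$ to be $v(\gamma^{-1}y)$ if $\gamma^{-1}y\in\Y$, and $0$ otherwise. This function is structured and agrees on $V$ with the earlier definition. The operation commutes with composition by $\xi^{-1}$ for $\xi\in\cL_1$.

Our second proposition plays the role of a major arc estimate.

\begin{proposition}\label{prop:major}
There is $\delta_0=\delta_0(Q_1,Q_2)>0$ with the following property. Let $N^\vartheta/2\le Y_1,Y_2\le N^{1/10}$, put $X_i=N/\sqrt{Y_i}$, and let $N^{-c}\le\tau\le1$. Let $v$ be structured and supported on $|y_\infty|\asymp X_1$, with $\|v\|\ll X_1$ and $\|v\|_*\ll\tau X_1^2$. Then, for all coefficients $|e(\xi,\zeta)|\le1$,
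\[
\Big\|\E_{\xi\in\Gamma_1,\,\xi\sim Y_1}\ \E_{\zeta\in\Gamma_2,\,\zeta\sim Y_2}e(\xi,\zeta)\,v\circ(\xi^{-1}\zeta)\Big\|\ll\tau^{\delta_0}X_2.
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main} assuming Propositions~\ref{prop:minor} and~\ref{prop:major}]
Write $y=dy'$ with $y'\in V$. Large values of $d$ contribute little. For fixed $d$ we replace $Q_i$ by $d^2Q_i$, and the congruence on $y$ becomes a congruence on $y'$. After approximating $1_\cD$ by smooth functions, it suffices to show that
\[
\Sigma=\sum_{y\in V}\Psi(y/N)F_1(y)F_2(y)=o(N^2),
\]
where $F_1=f_1\circ Q_1$ and $F_2=1_{a+q_0\Z^2}\cdot f_2\circ Q_2$.

\emph{Step 1: inserting the primes.} Put $\nu_\cS=\omega_\cS/\wt(\cS)$, and choose $y\in\Z^2$ at random in a disc of radius $\asymp N$ containing the support of $\Psi(\cdot/N)$. In the moments below we may treat the events $y\in\gamma\Z^2$ as independent, with probabilities $1/\det\gamma$. Indeed, each expansion has at most $N^{2/5+o(1)}$ terms, and \ref{L4} evaluates each term with error $O(1/N)$. In this model $\nu_\cS$ has mean $1$ and variance at most $1/\wt(\cS)$.

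Let $\cA_j,\cB_j,\cM_j$ correspond to $U=(\log\log N)^{2^j}$, for $1\le j\le I$. The sets $\cA_j,\cB_j$ are pairwise disjoint and have weights $\asymp\epsilon$. The sets $\cM_j,\cL_i$ have weights $\asymp\log(1/\vartheta)$. Cauchy--Schwarz gives
\[
\E_y\Big|\frac1I\sum_j\nu_{\cA_j}\nu_{\cB_j}-1\Big|\ll\frac1{\epsilon\sqrt I},\qquad
\E_y\nu_{\cA_j}\nu_{\cB_j}\big|\nu_{\cM_j}\nu_{\cL_1}\nu_{\cL_2}-1\big|\ll\frac1{\sqrt{\log(1/\vartheta)}},
\]
with constants independent of the parameters. We may take $\vartheta$ small and then $I$ large. So it suffices to bound $\Sigma$ with the extra weight $\omega_\cA\omega_\cM\omega_{\cL_1}\omega_\cB\omega_{\cL_2}$, for one value of $U$.

By \eqref{eq:similitude},
\[
F_1\omega_\cA\omega_\cM\omega_{\cL_1}=D_\cA D_\cM D_{\cL_1}F_1,\qquad
F_2\omega_\cB\omega_{\cL_2}=D_\cB D_{\cL_2}F_2,
\]
except where $p^2\mid Q_i(y)$ for some $i$ and some $p\ge U$. These exceptions contribute $o(N^2)$, by \eqref{eq:divisible} and Cauchy--Schwarz. It remains to prove
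\begin{equation}\label{eq:goal}
\sum_{y\in V}\Psi(y/N)\,(D_\cA D_\cM D_{\cL_1}F_1)(y)\,(D_\cB D_{\cL_2}F_2)(y)=o(N^2).
\end{equation}

\emph{Step 2: the uniform part.} Apply Lemma~\ref{lem:regularity} to $[F_1]_X$ with $\theta=X^2N^{-c}$, for each dyadic $X\in[\sqrt N,N]$. Adding the results, we get a structured $F_1^\flat$ with
\begin{equation}\label{eq:model}
\|[F_1^\flat]_X\|\ll X,\qquad\|[F_1-F_1^\flat]_X\|_*\ll X^2N^{-c}\qquad(N^{2/3}\le X\le N/2).
\end{equation}
Put
\[
B^\flat=\sum_{\xi\in\cL_1}\frac{f_1(\det\xi)}{\det\xi}\,F_1^\flat\circ\xi^{-1},\qquad B=D_{\cL_1}F_1-B^\flat.
\]
We check that $B$ and $G=D_{\cL_2}F_2$ satisfy the hypotheses of Proposition~\ref{prop:minor}. By \eqref{eq:similitude}, $\omega_{\cL_i}(y)\ll1$ for $0<|y|\ll N$. The pointwise bounds follow. The $\ell^2$ bound follows from \eqref{eq:sampling}, \eqref{eq:model} and the triangle inequality in $L^2(\Y)$.

For the last hypothesis, test functions of modulus above $N^c$ are handled by Cauchy--Schwarz. Let $\psi$ be a test function of modulus at most $N^c$, restricted to $X\le|y|<2X$, and let $\xi\in\cL_1$ have determinant $p$. The vectors $x\in V$ with $\xi x\notin V$ lie in one lattice of index $p$. By \ref{L3}, \eqref{eq:model} and \eqref{eq:sampling}, each of the following approximations has error $O(X^2N^{-c}/p)$:
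\[
\langle T_\xi^*F_1,\psi\rangle\approx\langle F_1,\psi\circ\xi\rangle\approx\int_\Y F_1^\flat\cdot(\psi\circ\xi)=\frac1p\int_\Y(F_1^\flat\circ\xi^{-1})\psi\approx\frac1p\langle F_1^\flat\circ\xi^{-1},\psi\rangle.
\]
Summing over $\xi$ gives the required bound. By Proposition~\ref{prop:minor}, we may replace $D_{\cL_1}F_1$ by $B^\flat$ in \eqref{eq:goal}.

\emph{Step 3: the structured part.} Put $v=D_\cA D_\cM F_1^\flat$, $G_1=D_\cA D_\cM F_1$ and $G_2=D_\cB F_2$. The remaining sum is
\begin{equation}\label{eq:structuredsum}
\sum_{\xi\in\cL_1,\ \zeta\in\cL_2}\frac{f_1(\det\xi)f_2(\det\zeta)}{\det\xi}\sum_{x\in V,\ \zeta x\in V}\Psi(\zeta x/N)\,G_2(x)\,v(\xi^{-1}\zeta x).
\end{equation}
By \ref{L3}, dropping the condition $\zeta x\in V$ costs $N^{2-\vartheta+O(c)}$. Restrict to $\xi\sim Y_1$ and $\zeta\sim Y_2$, with $Y_1,Y_2$ dyadic. Only $|x|\asymp X_2$ matters, and there $G_2$ has norm $O(X_2)$. Also $v$ may be restricted to an annulus $\cR$ on which $|y_\infty|\asymp X_1$.

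Since $|G_1|\le\omega_\cA\omega_\cM$, we have $\|1_\cR G_1\|\ll X_1$. We claim that $\|1_\cR G_1\|_*=o(X_1^2)$. For moduli $q\ge U$, use Cauchy--Schwarz. If $q<U$, each product $\alpha\gamma\in\cA\cM$ is invertible modulo $q$. Lemma~\ref{lem:halasz} and \ref{L3} then bound its contribution by $o(X_1^2/\det(\alpha\gamma))$, and the claim follows. Treating each $\alpha\gamma$ separately in \eqref{eq:model}, we also find that
\[
\|1_\cR v\|\le X_1N^{o(1)},\qquad\|1_\cR(v-G_1)\|_*\le X_1^2N^{-c+o(1)}.
\]

Let $v_1=(1_\cR G_1)^\flat$ be given by Lemma~\ref{lem:regularity} with $\theta=X_1^2N^{-c}$, and let $v_2=1_\cR v-v_1$. Proposition~\ref{prop:major} applies to $v_1$ with $\tau=o(1)$. After division by a factor $N^{o(1)}$, it applies to $v_2$ with $\tau=N^{-c}$. Separating variables and using Cauchy--Schwarz in $x$, we bound this part of \eqref{eq:structuredsum} by
\[
\frac1{\log Y_1}\cdot\frac{Y_2}{\log Y_2}\cdot o(X_2^2)=o\big(N^2/\log^2N\big),
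\]
uniformly in $Y_1,Y_2$. There are $O(\log^2N)$ such pairs, so \eqref{eq:goal} follows.
\end{proof}

\subsection{Roadmap of the proof of Proposition~\ref{prop:minor}}

The sum in Proposition~\ref{prop:minor} is a bilinear form in a combination of the operators $T_{\alpha^{-1}\beta}$, with $\alpha\in\cA$ and $\beta\in\cB$. We estimate a $k$th moment of this combination. A product of $k$ matrices $(\alpha^{-1}\beta)^{\pm1}$ typically has the form $gg_1^{-1}$, where $g$ and $g_1$ are integral and have determinant about $M$.

There are about $M^2$ such words and about $M^4$ such pairs $(g,g_1)$, so the products form a thin set. However, $k$ is nearly as large as the number of available primes, so only $M^{O(\kappa)}$ determinants occur. We show that different words rarely have the same product. The products therefore fill up, to within a factor $M^{O(\kappa)}$, all the pairs with these determinants. Any fixed power saving for an average over all matrices of one determinant will then suffice.

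That saving is Lemma~\ref{lem:onedet}. Its proof uses the primes in $\cM$ to pass to an average in which the determinant varies too. In the next two lemmas, $Z$ satisfies $\log N=Z^{o(1)}$ and $Z=N^{o(1)}$. A function on $V$ is \emph{at scale $N$} if $|y|=N^{1+o(1)}$ on its support.

\begin{lemma}\label{lem:dense}
Let $0<c<1$ and let $\delta>0$ be sufficiently small in terms of $c$. Let $\cH$ be the set of integral matrices $h\sim Z$ of prime determinant and distortion at most $Z^\delta$. If $H$ is at scale $N$, with $\|H\|\le N$ and $\|H\|_*\le N^{2-c}$, then
\[
\sum_{h,h'\in\cH}|\langle T_hH,T_{h'}H\rangle|\ll Z^{3-\delta}N^2.
\]
\end{lemma}

\begin{lemma}\label{lem:onedet}
Let $0<c<1$ and let $\delta>0$ be sufficiently small in terms of $c$. Let $n$ be an integer with $Z^4\le n\le N^{o(1)}$ and no prime factor in $(Z,2Z]$. Let $\cG$ be the set of integral matrices of determinant $n$ and distortion at most $Z^\delta$. Let $B,H$ be at scale $N$, with
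\[
\|B\|,\|H\|\le N,\qquad\|B\|_*\le N^{2-c},\qquad\|H\|_\infty\le N^{1/2},
\]
and suppose that $B$ is supported on $\bigcup_{g\in\cG}g\Z^2$. Then, for every $\cS\subset\{\gamma\in\Gamma_1:\gamma\sim Z\}$,
\[
\sum_{g\in\cG}|\langle T_gD_\cS B,H\rangle|\ll Z^{1/2-\delta}n^{1/2}N^2.
\]
\end{lemma}

\subsection{Words}

A \emph{move} is an expression $hh'^{-1}$ or $h'^{-1}h$, where the \emph{letters} $h,h'$ are integral matrices with distinct prime determinants. We call $\det h'$ its \emph{denominator}. A \emph{word} is a sequence $\bw=(w_1,\dots,w_k)$ of moves, and its \emph{product} is $w=w_k\cdots w_1$. It is \emph{valid at $y$} if $w_i\cdots w_1y\in V$ for $0\le i\le k$. With $T_\bw=T_{w_1}\cdots T_{w_k}$, we have $T_\bw F(y)=F(wy)$ when $\bw$ is valid at $y$, and $T_\bw F(y)=0$ otherwise.

A step of a word is \emph{stale} if one of its two primes occurs in an earlier step. A letter is \emph{marked} if another letter of the word has the same determinant. A word with at most $\eta k$ stale steps has at most $4\eta k$ marked letters.

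The \emph{domain} of $w$ is the lattice $\Lambda_w=\Z^2\cap w^{-1}\Z^2$. Its index divides the product of the denominators and is divisible by each unmarked denominator. Note that $w\Lambda_w=\Lambda_{w^{-1}}$.

\begin{lemma}\label{lem:words}
Let $\mathcal W$ be a finite set of words of length $k$, each having at most $\eta k$ stale steps and involving only primes up to $Y$. For every finitely supported $F$ there is $F'$ with $|F'|\le|F|$ such that
\[
\sum_{\bw\in\mathcal W}|\langle T_\bw F,F\rangle|\le Y^{20\eta k}\sum_{\bw\in\mathcal W}|\langle T_wF,F'\rangle|.
\]
\end{lemma}

\begin{proof}
Validity can be checked one prime at a time. Suppose that $y,wy\in V$. If $\ell$ occurs at most once in $\bw$, then each $w_i\cdots w_1y$ differs from $y$ or from $wy$ by an element of $GL_2(\Z_\ell)$, so it is primitive at $\ell$. If $\ell$ occurs $j\ge2$ times, the conditions at $\ell$ depend only on $y$ modulo $\ell^{j+1}$.

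Hence $T_\bw F$ is the restriction of $T_wF$ to a union of classes modulo $r^2$, where $r\le Y^{4\eta k}$ is the product of the determinants of the marked letters. There are at most $Y^{20\eta k}$ such classes in all, as $r$ varies. Take $F'$ to be the restriction of $F$ to the class that maximizes the sum on the right.
\end{proof}

For words with many stale steps we use a cruder bound. Suppose that $\varrho(y)$ words of $\mathcal W$ are valid at $y$, and that at most $D$ valid paths end at any one point. Then Cauchy--Schwarz gives
\begin{equation}\label{eq:schur}
\sum_{\bw\in\mathcal W}|\langle T_\bw F,F\rangle|\le D^{1/2}\,\|F\|\,\|\sqrt\varrho\,F\|.
\end{equation}

\subsection{Proof of Lemma~\ref{lem:dense}}

By \ref{L1} and \ref{L2}, each prime is the determinant of $O(Z^{1+4\delta})$ elements $h\in\cH$. A given $y\in V$ lies in $h\Z^2$ for $O(Z^{4\delta})$ of them. The pairs with equal determinants therefore contribute $O(Z^{2+8\delta}N^2)$.

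For the other pairs, $\langle T_hH,T_{h'}H\rangle=\langle T_{hh'^{-1}}H,H\rangle$. Their contribution is $\langle AH,H\rangle$ for a self-adjoint operator $A=\sum e(h,h')T_{hh'^{-1}}$ with $|e(h,h')|\le1$. In this proof only, let $k$ be an even integer with
\[
n:=Z^k=N^{2-c/4+o(1)},
\]
and let $\eta=\sqrt\delta$. Note that $k=Z^{o(1)}$. By the spectral theorem and H\"older's inequality, $\langle AH,H\rangle^k\le N^{2k-2}\langle A^kH,H\rangle$. So it suffices to show that $\langle A^kH,H\rangle\le n^{3-\delta}N^2$.

At each point, $O(Z^{3+8\delta})$ moves are valid. Of these, $O(kZ^{2+8\delta})$ involve one of $2k$ given primes. By \eqref{eq:schur}, the words with more than $\eta k$ stale steps contribute at most $n^{3-\eta/2+O(\delta)}N^2$, which is acceptable.

Each matrix $w$ is the product of at most $n^{O(\eta)}$ of the remaining words. To see this, choose the positions and values of the marked letters, and recover the other letters from right to left. Suppose that the product $u$ of the factors not yet recovered ends in an unmarked factor $h^{\pm1}$. Its prime $\ell$ is one of the at most $2k$ primes in $\det w$, and $h^{\mp1}\Z_\ell^2=u^{-1}\Z_\ell^2$. This determines $h^{\mp1}\Z^2$, so \ref{L2} leaves $O(Z^{4\delta})$ choices for $h$.

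There are at most $n^{4+O(\delta)}$ words. By Lemma~\ref{lem:words} and Cauchy--Schwarz, the remaining words contribute at most $n^{2+O(\eta)}S^{1/2}$, where
\[
S=\sum_\Lambda\sum_w\Big|\sum_{y\in\Lambda}H(wy)\overline{H'(y)}\Big|^2,\qquad|H'|\le|H|.
\]
Here, by positivity, $\Lambda$ ranges over all lattices of index at most $2^kn$, and $w$ over all linear maps with $w\Lambda\subset\Z^2$ and $\|w\|\le n^{3\delta}$.

Expand the square as a sum over $y,y'\in V\cap\Lambda$. If $y'\ne\pm y$, then by \ref{L1} and the divisor bound at most $N^{o(1)}$ lattices contain both vectors. Complete $y$ to a basis $y,z$ of $\Lambda$ and write $y'=ay+dz$, with $d\ne0$. For a fixed value of $wy$, the vector $wy'$ runs once over the points of a class modulo $d$ in a convex set. Hence
\[
\Big|\sum_wH(wy)\overline{H(wy')}\Big|\le\|H\|_1\|H\|_*.
\]
These terms contribute at most $N^{o(1)}\|H\|_1^3\|H\|_*\le N^{8-c+o(1)}$ to $S$.

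If $y'=\pm y$, there are at most $2^kn$ lattices to consider. Two maps $w$ that agree at $y$ differ by a map $x\mapsto v\det(y,x)/[\Z^2:\Lambda]$ with $v\in\Z^2$. So each value of $wy$ occurs at most $n^{2+O(\delta)}/N^2$ times, and these terms contribute at most $n^{3+O(\delta)}N^2$.

By the choice of $n$, we get $S\le n^2N^{4-c/4+O(\delta)}$. The remaining words thus contribute at most $n^3N^{2-c/8+O(\eta)}$, which is acceptable for small $\delta$.\qed

\subsection{Proof of Lemma~\ref{lem:onedet}}

Write $H=H^\flat+H^\sharp$, using Lemma~\ref{lem:regularity} with $\theta=N^{2-c/10}$. The coefficients in $H^\flat$ have total size at most $N^{c/10}$, and the moduli are at most $N^{c/10+o(1)}$. For fixed $g$ and $\gamma$ we have
\begin{equation}\label{eq:onedet}
\langle T_gT_\gamma^*B,H\rangle=\sum_{x,z\in V:\ gx=\gamma z}B(z)\overline{H(x)},
\end{equation}
because $gx=\gamma z$ is automatically primitive, the determinants being coprime. For $z\in V$, the condition $g^{-1}\gamma z\in V$ is a congruence condition of modulus $N^{o(1)}$. Each test function in $H^\flat$ therefore contributes at most $N^{c/5+o(1)}\|B\|_*$ to \eqref{eq:onedet}. The total contribution of $H^\flat$ is at most $N^{2-c/2}$.

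Let $S$ be the contribution of $H^\sharp$. For each lattice $\Lambda$ with a basis in $\cG$, fix one such basis $g_\Lambda$. In \eqref{eq:onedet}, $z$ lies in $\Lambda=\Z^2\cap\gamma^{-1}g\Z^2$, which has index $n$. By \ref{L1} and the assumption on $B$, we may suppose that $g_\Lambda$ is defined. Writing $z=g_\Lambda x'$ gives
\[
x=hx',\qquad h=g^{-1}\gamma g_\Lambda.
\]
The matrix $h$ is integral, has determinant $\det\gamma$, and has distortion at most $Z^{3\delta}$. The pair $(\Lambda,h)$ determines $(g,\gamma)$. Let $\cH(\Lambda)$ be the set of $h$ that occur with $\Lambda$. Since $\sum_{\Lambda,x'}|B(g_\Lambda x')|^2\le N^2$, Cauchy--Schwarz in $(\Lambda,x')$ gives
\begin{equation}\label{eq:mC}
S^2\le N^2\sum_{h,h'}m(h,h')\,C(h,h'),
\end{equation}
where $m(h,h')=\#\{\Lambda:h,h'\in\cH(\Lambda)\}$ and $C(h,h')=|\langle T_hH^\sharp,T_{h'}H^\sharp\rangle|$. From now on $h,h'$ range over the integral matrices of prime determinant in $(Z,2Z]$ and distortion at most $Z^{3\delta}$.

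We first show that
\begin{equation}\label{eq:m2}
\sum_{h,h'}m(h,h')^2=\sum_{\Lambda,\Lambda'}|\cH(\Lambda)\cap\cH(\Lambda')|^2\le n^2Z^{O(\delta)}.
\end{equation}
Since $g\Z^2=\gamma\Lambda+n\Z^2$, the set $\cH(\Lambda)$ has $O(Z^{4\delta})$ elements of each determinant. Suppose that $h\in\cH(\Lambda)\cap\cH(\Lambda')$ has determinant $p=\det\gamma$. Modulo $p$, both $g_\Lambda$ and $g_{\Lambda'}$ map $\ker h$ to $\ker\gamma$. So $u=g_{\Lambda'}\bar g_\Lambda$ preserves $\ker\gamma$, and $p\mid\det(uJ_1-J_1u)$. If $u\notin K_1$, then \eqref{eq:commutator} leaves $O(\log n)$ choices for $p$, which is acceptable in \eqref{eq:m2}.

If $u\in K_1$, then $g_{\Lambda'}$ lies on the conic $\det=n$ in the plane $K_1g_\Lambda$. Its upper left entry determines it up to two choices, so there are $O(Z^\delta\sqrt n)$ possibilities for $\Lambda'$. These pairs contribute at most $n^{3/2}Z^{2+O(\delta)}$. As $Z^4\le n$, this proves \eqref{eq:m2}.

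Lemma~\ref{lem:dense} gives $\sum C\ll Z^{3-\delta_1}N^2$ for some $\delta_1=\delta_1(c)>0$, provided $3\delta\le\delta_1$. Also, two non-proportional points in the support of $H^\sharp$ lie together in $O(\log N)$ lattices of prime index. Therefore
\[
\sum_h\|T_hH^\sharp\|^4\ll Z^{12\delta}\big(N^4\log N+ZN^2\|H^\sharp\|_\infty^2\big),
\]
and so $\sum C^4\le Z^{O(\delta)}N^8$. H\"older's inequality in \eqref{eq:mC} now yields
\[
S^2\le N^2\Big(\sum m^2\Big)^{1/2}\Big(\sum C\Big)^{1/3}\Big(\sum C^4\Big)^{1/6}\ll nZ^{1-\delta_1/3+O(\delta)}N^4.
\]
The lemma follows when $\delta$ is small compared with $\delta_1$.\qed

\subsection{Words in \texorpdfstring{$\cA$ and $\cB$}{A and B}}

We return to the parameters $k$ and $M=U^k$ fixed at the start of the section, and put $\eta=\kappa^2$. From now on a word has the shape
\[
w_i=\beta_i^{-1}\alpha_i\quad(i\text{ odd}),\qquad w_i=\alpha_i^{-1}\beta_i\quad(i\text{ even}),\qquad\alpha_i\in\cA,\ \beta_i\in\cB.
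\]
Call a $\Z_\ell$-lattice in $\Q_\ell^2$ \emph{special} if it equals $\gamma\Z_\ell^2$ or $\gamma^{-1}\Z_\ell^2$, where $\gamma\in\cA\cup\cB$ has determinant $\ell$. The next lemma uses the fact that $Q_1$ and $Q_2$ are not proportional.

\begin{lemma}\label{lem:transverse}
Let $d$ be a product of at most two distinct determinants of elements of $\cB$. For each prime $\ell\mid d$, let $L_\ell$ be a $\Z_\ell$-lattice in $\Q_\ell^2$.
\begin{enumerate}[label=(\roman*)]
\item If $d=\ell$ is prime, then $\alpha L_\ell$ is special for $O(U^\epsilon)$ elements $\alpha\in\cA$.
\item There are $O(U^{2+2\epsilon}/d)$ pairs $\alpha\ne\alpha'$ in $\cA$ such that $\alpha'\alpha^{-1}L_\ell$ is special for all $\ell\mid d$.
\end{enumerate}
The same holds with $\cA$ and $\cB$ interchanged.
\end{lemma}

\begin{proof}
Put $t=\alpha$ in (i) and $t=\alpha'\bar\alpha$ in (ii). Then $t\in\cO_1$ is a unit at each $\ell\mid d$. Two solutions $t,t_0$ send $L_\ell$ to the same special lattice, as one sees by comparing covolumes. So $tt_0^{-1}$ preserves a $J_2$-invariant line modulo $\ell$. Since $J_1$ and $J_2$ have no common invariant line modulo $\ell$, the matrix $tt_0^{-1}$ is scalar modulo $\ell$.

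All solutions thus lie in $\Z t_0+d\cO_1$, which has index $d$ in $\cO_1\cong\Z^2$. We have $\|t\|^2\ll U^{1+\epsilon}$ in (i) and $\|t\|^2\ll U^{2+2\epsilon}$ in (ii). Comparing determinants shows that at most two solutions give proportional values of $t$. Now apply \ref{L3}.
\end{proof}

If $y\in V$ and $\alpha y\in\beta\Z^2$, then $\alpha(\Z_\ell y+\ell\Z_\ell^2)$ is special for $\ell=\det\beta$. Hence
\begin{equation}\label{eq:degree}
\#\{\alpha\in\cA:\alpha y\in\beta\Z^2\}\ll U^\epsilon\qquad(y\in V,\ \beta\in\cB),
\end{equation}
and symmetrically. In particular, $O(U^{1+2\epsilon})$ moves are valid at each point.

Let $m(w)$ be the number of words of length $k$ with product $w$ and at most $\eta k$ stale steps.

\begin{lemma}\label{lem:flat}
We have $\sum_wm(w)^2\le M^{2+O(\eta)}$.
\end{lemma}

\begin{proof}
Write
\[
w=\alpha_k^{-1}t_{k-1}\cdots t_1\alpha_1,
\]
where $t_i=\beta_{i+1}\beta_i^{-1}$ for odd $i$ and $t_i=\alpha_{i+1}\alpha_i^{-1}$ for even $i$. At a cost of $M^{o(1)}$, we may fix $\alpha_1$, $\alpha_k$ and the set $I$ of indices $i$ for which $t_i$ contains a marked letter. We have $|I|\le4\eta k$.

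Put $u_i=\alpha_k^{-1}t_{k-1}\cdots t_i$ for $1\le i\le k$. For a matrix $u$, let $X_i(u)$ count the primes $\ell$ for which $u^{-1}\Z_\ell^2$ is special. Here $\ell$ runs over the determinants in $\cB$ if $i$ is odd, and over those in $\cA$ if $i$ is even. If $i\notin I$, both primes of $t_i$ are counted by $X_i(u_i)$. So, given $u_i$, there are at most $d_i$ candidates for the pair of letters in $t_i$, where
\[
d_i=X_i(u_i)^2\quad(i\notin I),\qquad d_i=U^3\quad(i\in I).
\]

Given $w$, try to recover the word by choosing $t_1,t_2,\dots$ in turn, uniformly among the candidates. Each word with product $w$ is found with probability at least $\prod_id_i^{-1}$, so these numbers sum to at most $1$. By Cauchy--Schwarz, $m(w)^2$ is at most the sum of $\prod_id_i$ over the words with product $w$. Thus
\begin{equation}\label{eq:kraft}
\sum_wm(w)^2\le\sum_\bw\prod_{i=1}^{k-1}d_i.
\end{equation}

Away from its own two primes, $t_i$ fixes the special lattices counted by $X_i$, because it commutes with the matrices defining them. Hence $X_i(u_i)\le2+X_i(u_{i+1})$. The letters of $t_{i+1}$ come from the other field. Expanding the square and using Lemma~\ref{lem:transverse}(ii), we get, for any fixed $u_{i+2}$,
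\[
\sum_{t_{i+1}\ne1}\big(2+X_i(u_{i+2}t_{i+1})\big)^2\ll U^{2+2\epsilon}\Big(1+\sum_{U\le\ell\le U^{1+\epsilon}}\frac1\ell\Big)^2\ll U^{2+2\epsilon}.
\]
In \eqref{eq:kraft}, replace $X_i(u_i)$ by $2+X_i(u_{i+1})$, and sum over $t_1,t_2,\dots,t_{k-1}$ in this order. The sum over $t_{i+1}$ absorbs the $i$th factor. It is $O(U^{2+2\epsilon})$ if $i,i+1\notin I$, and at most $U^6$ otherwise. The first sum and the last factor are each at most $U^3$. The total is at most $M^{2+O(\eta)}$.
\end{proof}

Call an integer \emph{admissible} if it is a product of at most $k$ determinants of elements of $\cA\cup\cB$, with repetitions allowed. The number of admissible integers is at most
\begin{equation}\label{eq:admissible}
\binom{|\cA|+|\cB|+k}{k}\le M^{\kappa+2\epsilon}.
\end{equation}
A lattice is \emph{skew} if its index is admissible and it has no basis of distortion at most $M^\kappa$. Let $E$ be the union of the skew lattices. A word of length $k$ is \emph{bad} if it has more than $\eta k$ stale steps, or $m(w)>M^\kappa$, or $\Lambda_w$ is skew. Let $\varrho(y)$ be the number of bad words valid at $y$.

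On $V$, both $1_E$ and $\varrho$ are periodic modulo
\[
W=\prod_{\gamma\in\cA\cup\cB}(\det\gamma)^{k+1}=N^{o(1)}.
\]
Densities and means below are taken over the primitive classes modulo $W$. A lattice of index $n\mid W$ has density at most $1/n$.

\begin{lemma}\label{lem:bad}
The set $E$ has density at most $M^{-\kappa/2}$, and $\varrho$ has mean at most $M^{1-\kappa^3/2}$.
\end{lemma}

\begin{proof}
If $y\in V$ lies in a skew lattice of index $n$, then $n\mid\det(v,y)$ for some $v$ with $0<|v|\ll\sqrt nM^{-\kappa}$. When the coordinates of $v$ have greatest common divisor $j$, this condition has density at most $j/n$. Summing over $v$ gives $O(M^{-2\kappa}\log M)$. The first assertion follows from \eqref{eq:admissible}.

At most $M^{1+3\epsilon}$ words are valid at any point. So the words with skew domain contribute at most $M^{1+3\epsilon-\kappa/2}$ to the mean of $\varrho$. By Lemma~\ref{lem:flat}, at most $M^{2-\kappa+O(\eta)}$ words have at most $\eta k$ stale steps and $m(w)>M^\kappa$. Their domains have index at least $M^{1-4\eta}$, so they contribute at most $M^{1-\kappa+O(\eta)}$.

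It remains to treat the words with many stale steps. For a word $\bw$ of any length, let $\Lambda(\bw)$ be the lattice of those $y\in\Z^2$ for which every $w_i\cdots w_1y$ is integral. Give $\bw$ the mass $1/[\Z^2:\Lambda(\bw)]$ if it is valid somewhere, and mass $0$ otherwise. The mass bounds the density of the points at which $\bw$ is valid.

Append a move, say $\beta^{-1}\alpha$, to a word of positive mass. The mass is multiplied by at most $1/\det\beta\le1/U$, unless $\alpha w\Lambda(\bw)\subset\beta\Z^2$. In this exceptional case the factor is at most $1$, and $\det\beta$ divides the index of $w\Lambda(\bw)$, so it already occurs in $\bw$. Since $w\Lambda(\bw)$ contains a primitive vector, \eqref{eq:degree} shows that there are $O(kU^\epsilon)$ exceptional moves.

The factors therefore sum to $O(U^{1+2\epsilon})$ over all moves, and to $O(kU^\epsilon)=O(U^{1-\kappa+\epsilon})$ over the stale ones. The words with more than $\eta k$ stale steps have total mass at most $M^{1-\kappa\eta+O(\epsilon)}$. As $\kappa\eta=\kappa^3$ and $\epsilon=\kappa^4$, the lemma follows.
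\end{proof}

\subsection{Proof of Proposition~\ref{prop:minor}}

For dyadic $Z$, let $\cM_Z=\{\gamma\in\cM:\gamma\sim Z\}$; we consider only those $Z$ for which this is non-empty. Because of the factor $\Psi(y/N)$, we may replace $D_\cM B$ by $\sum_ZD_{\cM_Z}B_Z$, where $B_Z$ is the restriction of $B$ to an annulus
\[
N/(U\sqrt Z)\ll|z|\ll N/\sqrt{UZ}.
\]
Likewise we may suppose that $G$ is supported on $|x|\ll N/\sqrt U$.

\emph{Step 1: removing exceptional points.} Let $E'$ be the union of $E$ and of the primitive classes $z$ modulo $W$ for which
\[
\sum_{\gamma\in\cM_Z}\varrho(\gamma z)>ZM^{1-\kappa^3/4}\quad\text{for some }Z.
\]
Each $\gamma$ permutes these classes. By Lemma~\ref{lem:bad} and Markov's inequality, $E'$ has density at most $M^{-\kappa^3/5}$.

Write $\omega=\omega_\cM$. For $0<|z|\le N$ we have $\omega(z)\le\omega_0:=3\log N/(\vartheta\log M)$. Put
\[
R=U^{\kappa^3/20},\qquad\pi=(1-\omega/\omega_0)^{\lceil\omega_0/R\rceil},\qquad B_Z'=\pi(1-1_{E'})B_Z,\qquad F=\sum_ZD_{\cM_Z}B_Z'.
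\]
Since $M^{\lceil\omega_0/R\rceil}=N^{o(1)}$, expanding the power writes $\pi(1-1_{E'})$ as a combination of indicators of residue classes, with coefficients of total size $N^{o(1)}$. Hence
\begin{equation}\label{eq:stilluniform}
\|B_Z'\|_*\le N^{2-c+o(1)}.
\end{equation}

We have $0\le1-\pi\le2\omega/R$, and $\omega$ has bounded mean square. Cauchy--Schwarz gives $\|B_Z-B_Z'\|_1\ll N^2/(UZR)$. By \eqref{eq:degree}, replacing every $B_Z$ by $B_Z'$ changes the sum in the proposition by
\[
\ll U^{1+2\epsilon}\sum_Z|\cM_Z|\frac{N^2}{UZR}\ll\frac{U^{2\epsilon}}RN^2=o(N^2).
\]

Next,
\[
|F(x)|^2\le\omega(x)\sum_Z\sum_{\gamma\in\cM_Z}|B_Z'(\gamma^{-1}x)|^2.
\]
Moreover $\omega(\gamma z)\le1+\omega(z)$ and $(1+\omega)\pi^2\ll R$. Together with the definition of $E'$, this gives
\begin{equation}\label{eq:Fnorms}
\|F\|^2\ll RN^2/U,\qquad\|\sqrt\varrho\,F\|^2\le M^{1-\kappa^3/4+o(1)}N^2.
\end{equation}

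\emph{Step 2: passing to a moment.} After separating variables and applying Cauchy--Schwarz, it suffices to prove that $\|AF\|=o(\sqrt UN)$ for every operator
\[
A=\sum_{\alpha\in\cA,\ \beta\in\cB}e(\alpha,\beta)T_{\alpha^{-1}\beta},\qquad|e(\alpha,\beta)|\le1.
\]
We will show that
\begin{equation}\label{eq:moment}
\big\langle(A^*A)^{k/2}F,F\big\rangle\le\sum_\bw|\langle T_\bw F,F\rangle|\le M^{1-\kappa^3/9}N^2.
\end{equation}
By the spectral theorem, $\|AF\|^k\le\|F\|^{k-2}\langle(A^*A)^{k/2}F,F\rangle$. So \eqref{eq:Fnorms} and \eqref{eq:moment} give $\|AF\|\ll U^{1/2-\kappa^3/9}R^{1/2}N$, which is enough.

\emph{Step 3: bounding the moment.} By \eqref{eq:schur} and \eqref{eq:Fnorms}, the bad words contribute at most $M^{1-\kappa^3/8+O(\epsilon)}N^2$. By Lemma~\ref{lem:words}, the other words contribute at most
\begin{equation}\label{eq:good}
M^{\kappa+O(\eta)}\sum_w|\langle T_wF,F'\rangle|,\qquad|F'|\le|F|,
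\end{equation}
where $w$ runs over their distinct products.

For each non-skew lattice of admissible index, fix a basis $g_1$ of distortion at most $M^\kappa$. If $g_1$ is the chosen basis of $\Lambda_w$, then $g=wg_1$ is an integral matrix of distortion at most $M^{2\kappa}$, and
\[
\langle T_wF,F'\rangle=\langle T_gF,T_{g_1}F'\rangle.
\]
The determinants $n_1=\det g_1$ and $n=\det g$ are the indices of $\Lambda_w$ and $\Lambda_{w^{-1}}$. Both are admissible and lie between $M^{1-4\eta}$ and $M^{1+\epsilon}$.

Fix $n$ and $g_1$. For each $Z$, apply Lemma~\ref{lem:onedet}, with $c/2$ in place of $c$, to the functions
\[
\sqrt Z\,B_Z'\qquad\text{and}\qquad\frac{N\,T_{g_1}F'}{\|T_{g_1}F'\|+N/M}.
\]
The norm conditions follow from \eqref{eq:stilluniform} and the hypotheses on $B$. Since $M^\vartheta/2\le Z\le M^{1/10}$ and $\kappa$ is small, we have $Z^4\le n$ and $M^{2\kappa}\le Z^\delta$. The support condition holds because $B_Z'$ vanishes on $E$. Summing over $Z$, we get
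\[
\sum_{\det g=n}|\langle T_gF,T_{g_1}F'\rangle|\ll M^{-\vartheta\delta}n^{1/2}N\big(\|T_{g_1}F'\|+N/M\big).
\]
By \ref{L1}, the sum of $\|T_{g_1}F'\|$ over the chosen bases of determinant $n_1$ is at most $\sigma(n_1)^{1/2}\|F\|$. Finally we sum over $n$ and $n_1$ using \eqref{eq:admissible}. This bounds \eqref{eq:good} by $M^{1-\vartheta\delta+O(\kappa)}N^2$. As $\delta$ depends only on $c$, we obtain \eqref{eq:moment} when $\kappa$ is small enough.\qed

\subsection{Proof of Proposition~\ref{prop:major}}

Let $u$ be obtained from $v$ by replacing $y_\infty$ with $X_1y_\infty$. Then $u$ is supported over a fixed annulus. In this proof, norms and inner products are those of $L^2(\Y)$. By \eqref{eq:sampling}, $\|u\|\ll1$, and $|\int u\psi|\ll\tau$ for test functions of modulus at most $N^{O(c)}$.

The group $GL_2^+(\R)\times\prod_\ell GL_2(\Z_\ell)$ acts unitarily by $\rho(g)u=(\det g_\infty)^{-1/2}u\circ g^{-1}$. We regard $\xi$ and $\zeta$ as elements of this group, after dividing their real components by $\sqrt{Y_1}$ and $\sqrt{Y_2}$. These components then lie in a fixed compact set. By \eqref{eq:sampling} again, it suffices to bound
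\[
S=\Big\|\E_{\xi,\zeta}e'(\xi,\zeta)\rho(\zeta^{-1}\xi)u\Big\|^2
\]
by $O(\tau^{2\delta_0})$, for bounded coefficients $e'$.

Let $E_du$ be obtained by averaging the non-real coordinates over classes modulo $d$, and put $u_q=\sum_{d\mid q}\mu(q/d)E_du$. The maps $u\mapsto u_q$ are mutually orthogonal projections that commute with $\rho$, and $u=\sum_{q\le N^{O(c)}}u_q$. With $\phi_q(g)=|\langle\rho(g)u_q,u_q\rangle|$, we get
\[
S\ll\sum_q\E_{\xi,\xi',\zeta,\zeta'}\phi_q(\xi'^{-1}\zeta'\zeta^{-1}\xi).
\]
The function $\phi_q$ depends only on $g_\infty$ and on $g$ modulo $q$. On compact sets it is Lipschitz in $g_\infty$ with constant $N^{O(c)}$, since $u_q$ is a combination of test functions with coefficients of total size $N^{O(c)}$.

\emph{Step 1: from primes to Haar measure.} Identify $\cO_i$ with $\Z^2$. Consider the $\gamma\in\Gamma_i$ with $\gamma\sim Y$ that lie in a square of side $Y^{2/5}$ and in a class modulo $q\le Y^{1/10}$. Sieving the norm form by the primes up to $Y^{1/100}$, the upper bound sieve shows that there are
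\[
\ll\frac{Y^{4/5}}{\varphi(q)^2\log Y}
\]
of them. We may therefore majorize each of the four averages by an integral, losing a factor $O((q/\varphi(q))^2)$ each time. The errors from the Lipschitz bound sum to $N^{O(c)-\vartheta/10}\le\tau$. Using the invariance of Haar measure under inversion and multiplication, we obtain
\begin{equation}\label{eq:haar}
S\ll\tau+\sum_q\Big(\frac q{\varphi(q)}\Big)^8\int\phi_q(tst')\,dt\,ds\,dt'.
\end{equation}
Here $t,t'\in\cO_1\otimes(\R\times\Z/q\Z)$ and $s\in\cO_2\otimes(\R\times\Z/q\Z)$. Their real components range over fixed compact sets of matrices of positive determinant. The finite factors carry the uniform probability measure, and $\phi_q$ is extended by zero to matrices that are not invertible modulo $q$.

The differential of $(t,s,t')\mapsto tst'$ at $(1,1+J_2,1)$ has in its image
\[
1,\qquad J_2,\qquad J_1+J_1J_2,\qquad J_1+J_2J_1.
\]
Since $J_1J_2+J_2J_1$ is scalar, the image contains $K_1+K_1J_2=M_2(\Q)$. So Lemma~\ref{lem:jacobian} applies to $\phi_q/\|u_q\|^2$. For some $\delta\in(0,1/2]$, it bounds the integral in \eqref{eq:haar} by
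\begin{equation}\label{eq:Iq}
\ll q^{\delta/4}\|u_q\|^{2-4\delta}I_q^\delta,\qquad I_q=\int_{\mathcal K}\ \E_{g\in GL_2(\Z/q\Z)}\phi_q(g_\infty,g)^2\,dg_\infty,
\end{equation}
where $\mathcal K\subset GL_2^+(\R)$ is a fixed compact set.

\emph{Step 2: two bounds for $I_q$.} Lemma~\ref{lem:quasirandom} gives $I_q\ll\|u_q\|^4/\varphi(q)$. We claim that also $I_q\ll q^{O(1)}\tau^{1/3}$.

Let $h_1,h_2$ be functions on $\R^2$ obtained from $u_q$ by fixing the class modulo $q$. They are supported on a fixed annulus and have $L^2$ norm $O(q)$. Their integrals over convex sets are $O(q^3\tau)$. It suffices to bound
\[
\int_{\|g\|\le C}\Big|\int h_1(x)\overline{h_2(gx)}\,dx\Big|^2dg=\iint h_1(x)\overline{h_1(x')}\int_{\|g\|\le C}\overline{h_2(gx)}h_2(gx')\,dg\,dx\,dx',
\]
where $g$ ranges over all real matrices of norm at most a constant $C$. The inner integral is always $O(q^2)$. So the region $|\det(x,x')|\le\varsigma$ contributes $O(q^4\varsigma)$, by Cauchy--Schwarz. Outside this region, change variables from $g$ to $(gx,gx')$, with Jacobian $\det(x,x')^2$. For fixed $gx$, the vector $gx'$ ranges over a convex set, so the inner integral is $O(q^4\tau/\varsigma^2)$. Taking $\varsigma=\tau^{1/3}$ proves the claim.

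Use the second bound for $q\le q_1$ and the first for $q>q_1$. By \eqref{eq:haar} and \eqref{eq:Iq},
\[
S\ll\tau+q_1^{O(1)}\tau^{\delta/3}+q_1^{-\delta/2}\sum_q\|u_q\|^2.
\]
The last sum is $O(1)$. Choosing $q_1$ to be a small power of $1/\tau$ completes the proof of the proposition, and with it the proof of Theorem~\ref{thm:main}.\qed

\section{Proof of Theorem~\ref{thm:linear}}\label{sec:linear}

We group the points into families $\{gx\}$, where $x$ is fixed and $g$ has a given determinant. Within a family the values $f(L(gx))$ behave like independent signs, while each $R_i$ takes comparatively few values. The notation of Section~\ref{sec:main} is no longer in force.

After a unimodular change of variables, we may assume that $L(m,n)$ is a multiple of $n$. Choose constants $\Delta,S,p_0$, each large in terms of the preceding ones. Implied constants do not depend on them. Consider the primes $p\ge p_0$ which, for every quadratic $R_i$, are the determinant of an element of the ring $\Z[J]$ attached to $R_i$. By Chebotarev's theorem their reciprocals have infinite sum. So there are infinitely many pairwise coprime squarefree products $M$ of these primes with
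\[
S\le\sum_{p\mid M}\frac1p\le S+1.
\]
The weights $\frac M{\varphi(M)}1_{(n,M)=1}$ are independent, with mean $1$ and variance $O(e^S)$. The average of sufficiently many of them is as close to $1$ in mean as we wish. It therefore suffices to prove, for each fixed such $M$, that
\begin{equation}\label{eq:lineargoal}
\frac M{\varphi(M)}\Big|\sum_{\substack{y=(m,n)\in N\cD\\ y\equiv a\,(q),\ (n,M)=1}}f(L(y))\prod_ib_i(R_i(y))\Big|\ll\Big(\frac1{\Delta^2}+\frac1S+\Delta^6\theta^{S/2}+o(1)\Big)N^2,
\end{equation}
where $\theta=e/2^{3/2}<1$.

\emph{Step 1: choosing the families.} Let $\cF$ be the set of lattices of index $M$ whose reduction modulo each $p\mid M$ is a line other than $n=0$. Then $|\cF|=M$. The points with $(n,M)=1$ are partitioned among these lattices, with equal densities. Discarding a proportion $\varsigma$ of $\cF$ thus costs $O(\varsigma N^2)$ in \eqref{eq:lineargoal}.

For $\Lambda\in\cF$, let $\omega_i(\Lambda)$ count the primes $p\mid M$ such that $R_i$ vanishes on $\Lambda$ modulo $p$. For random $\Lambda$ these events are independent, with probabilities $\deg(R_i)/p$. By Chebyshev's inequality, after discarding a proportion $O(1/S)$ we have $\omega_i\ge1$ for linear $R_i$, and $3S/2\le\omega_i\le3S$ for quadratic $R_i$.

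We also discard the lattices with a non-zero vector shorter than $\sqrt M/\Delta$. A shortest vector has the form $dv$, where $v\in V$, $d\mid M$, and the second coordinate of $v$ is coprime to $M/d$. It lies in at most $d$ lattices of $\cF$. By inclusion--exclusion, the number of discarded lattices is
\[
\ll\sum_{d\mid M}d\cdot\frac M{d^2\Delta^2}\cdot\frac{\varphi(M/d)}{M/d}+M^{2/3}=\frac M{\Delta^2}+M^{2/3}\ll\frac M{\Delta^2}.
\]
For each remaining lattice choose one basis of distortion $O(\Delta)$, and let $\cG$ be the set of these bases.

Say that $g\in\cG$ is \emph{active} at $x\in\Z^2$ if $y=gx$ occurs in the sum \eqref{eq:lineargoal}. This forces $|x|\ll\Delta N/\sqrt M$, and means over $x$ will refer to this range. Let $s(x)$ be the number of active $g$, and let $k(x)$ be the number of distinct pairs $(i,R_i\circ g)$ with $g$ active. The mean of $s(x)$ is at most $\varphi(M)+o(1)$.

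\emph{Step 2: counting the forms $R_i\circ g$.} We claim that
\begin{equation}\label{eq:fewforms}
\E_xk(x)\ll\Delta^4\theta^S\varphi(M).
\end{equation}
If $R_i$ is linear, the coefficients of $R_i\circ g$ are $O(\Delta\sqrt M)$ and share a prime factor $p\ge p_0$. There are $O(\Delta^2M/p_0)$ such forms, which is acceptable for large $p_0$.

Let $R_i$ be quadratic and let $g\in\cG$. For each prime $p$ counted by $\omega_i(g\Z^2)$, there is $\gamma_p\in\Z[J]$ of determinant $p$ with $g\Z^2\subset\gamma_p\Z^2$. Indeed, the images of $\gamma_p$ and $\bar\gamma_p$ are the two zero lines of $R_i$ modulo $p$. For a set $I$ of these primes put
\[
g_I=\upsilon\Big(\prod_{p\in I}\bar\gamma_p\gamma_p^{-1}\Big)g,
\]
where the unit $\upsilon\in\Z[J]$ of determinant $1$ is chosen to make $\|g_Ig^{-1}\|$ bounded. The matrices $g_I$ are integral and have determinant $M$ and distortion $O(\Delta)$. They span distinct lattices, and $R_i\circ g_I=R_i\circ g$ by \eqref{eq:similitude}. There are $O(\Delta^4\sigma(M))=O(\Delta^4e^SM)$ matrices of this determinant and distortion. Hence the number of forms $R_i\circ g$ with $g\in\cG$ is
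\[
\ll\Delta^4e^SM\,2^{-3S/2}=\Delta^4\theta^SM.
\]

Fix one such form $R'$. It vanishes identically modulo at most $3S$ primes dividing $M$. Modulo each other $p\mid M$ it is a non-zero multiple of the square of a linear form. For these $p$ we have $p\nmid R'(x)$ whenever $R'$ is counted in $k(x)$, because $gx\not\equiv0\pmod p$ for active $g$. So $R'$ is counted on a set of $x$ of density at most $(1-1/p_0)^{-3S}\varphi(M)/M\le2\varphi(M)/M$. This proves \eqref{eq:fewforms}.

\emph{Step 3: the union bound.} Divide the range of $x$ into cells, each the intersection of a square of side $\varsigma N$ with a class modulo $qM$. Since $\cD$ is Jordan measurable and $M$ is fixed, the cells that meet one of the sets $g^{-1}(N\partial\cD)$ are negligible as $\varsigma\to0$. On any other cell the active set is constant. Write $s$ and $k$ for the values of $s(x)$ and $k(x)$ there.

Choose $x$ at random in such a cell and put $\epsilon_g=f(L(gx))$. Splitting each $b_i$ into real and imaginary parts and using multilinearity, we get
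\begin{equation}\label{eq:signs}
\Big|\sum_{g\text{ active}}\epsilon_g\prod_ib_i(R_i(gx))\Big|\le2^t\max_{z\in\{-1,1\}^k}\Big|\sum_{g\text{ active}}\epsilon_g\prod_iz_{i,R_i\circ g}\Big|.
\end{equation}
The right side is a continuous function of $(\epsilon_g)$ that does not involve the $b_i$.

The bottom row of $g\in\cG$ is primitive and has length $\gg\sqrt M/\Delta$. It determines the top row up to adding multiples of itself, hence up to $O(\Delta^2)$ choices. So the active set splits into $O(\Delta^2)$ parts, in each of which the forms $L\circ g$ are pairwise non-proportional.

Consider any limit law of $(\epsilon_g)$ as $N\to\infty$. By Theorem~\ref{thm:gowers}, each $\epsilon_g$ is orthogonal to all monomials in the other variables of its part and their conjugates. Each part is therefore a bounded martingale difference sequence. By the Azuma--Hoeffding inequality and a union bound over $z$, the right side of \eqref{eq:signs} has expectation $O(\Delta^2\sqrt{sk})+o(1)$.

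Now sum over the cells, using Cauchy--Schwarz and \eqref{eq:fewforms}. The lattices that we kept contribute to \eqref{eq:lineargoal} at most a constant times
\[
\frac M{\varphi(M)}\cdot\frac{\Delta^2N^2}M\cdot\Delta^2\big(\varphi(M)\cdot\Delta^4\theta^S\varphi(M)\big)^{1/2}+o(N^2)=\big(\Delta^6\theta^{S/2}+o(1)\big)N^2.
\]
This proves \eqref{eq:lineargoal}.\qed

\section{Applications}\label{sec:applications}

\subsection{Proofs of Theorem~\ref{thm:chowla} and Corollary~\ref{cor:omega}}

Let $|z|=1$ and $z\ne1$. By the prime number theorem in progressions, $\sum_{p\equiv1\,(q)}(1-\Re zp^{-it})/p=\infty$ for all $q$ and $t$. Given $R$ and $\chi$, we can choose $q$ so that these primes lie in $\mathcal P_R$ and satisfy $\chi(p)=1$. Hence $z^{\Omega(n)}$ is $R$-aperiodic for every irreducible $R$ of degree one or two.

Outside $O(N)$ points, $\lambda(P(m,n))$ equals, up to a constant sign, the product of $\lambda(R(m,n))$ over the irreducible factors $R$ of odd multiplicity. If one of these is linear, apply Theorem~\ref{thm:linear}. Otherwise there are one or two, and we apply Theorem~\ref{thm:main}, with $f_2=1$ and an auxiliary $Q_2$ if there is only one. This proves Theorem~\ref{thm:chowla}.

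Corollary~\ref{cor:omega} follows from Weyl's criterion and Theorem~\ref{thm:main}, applied to $z_1^\Omega$ and $z_2^\Omega$ with $(z_1,z_2)\ne(1,1)$.\qed

\subsection{Proof of Theorem~\ref{thm:FH}(i)}

Call a bounded function on $\N^2$ \emph{regular} if it can be approximated arbitrarily well, in the seminorm $\limsup_N\E_{1\le m,n\le N}|\cdot|$, by finite combinations of indicators of intersections of a sector with a residue class. Regular functions have mean values, and products of regular functions are regular.

\begin{lemma}\label{lem:regular}
Let $R$ be irreducible of degree one or two. If $g\colon\N\to[-1,1]$ is completely multiplicative and not $R$-aperiodic, then $g\circ R$ is regular.
\end{lemma}

\begin{proof}
On $\mathcal P_R$, the function $g$ is at finite pretentious distance from some $\chi(p)p^{it}$. Since $g$ is real, the same is true of the conjugate, so
\[
\sum_{p\in\mathcal P_R}\frac{1-\Re\chi^2(p)p^{2it}}p<\infty.
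\]
Up to finitely many primes, $\mathcal P_R$ is the set of primes in a union of reduced residue classes. Hence $t=0$ and $\chi(p)=\pm1$ for all large $p\in\mathcal P_R$. It follows that $\sum_{p\in\mathcal P_R}|g(p)-\chi(p)|/p<\infty$.

Let $g_z$ be the completely multiplicative function that agrees with $g$ on the primes up to $z$ and with $\chi$ on the others. For large $z$, the value $g_z(R(y))$ is determined by the sign of $R(y)$ and a residue class of $y$, outside a set of arbitrarily small density. So $g_z\circ R$ is regular. If $R(y)\ne0$, then
\[
|g(R(y))-g_z(R(y))|\le\sum_{p\in\mathcal P_R,\ p>z}|g(p)-\chi(p)|\,1_{p\mid R(y)}+2\sum_{p>z}1_{p^2\mid R(y)}.
\]
By \eqref{eq:divisible}, or its evident analogue for linear $R$, the upper mean of the right side tends to $0$ as $z\to\infty$.
\end{proof}

Write $P=c\prod_iR_i^{e_i}$, with pairwise non-proportional irreducible $R_i$. Then $f(P)=f(c)\prod_ig_i(R_i)$, where $g_i=f^{e_i}$. If $g_i$ is aperiodic for some linear $R_i$, the mean is $0$ by Theorem~\ref{thm:linear}. Otherwise the product over the linear factors is regular, by Lemma~\ref{lem:regular}. If now $g_i$ is $R_i$-aperiodic for some quadratic $R_i$, the mean is $0$ by Theorem~\ref{thm:main}, applied on sectors and residue classes. In the remaining case $f\circ P$ is regular, so it has a mean value.\qed

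\section{Open questions}\label{sec:open}

Our proof of Theorem~\ref{thm:main} is a spectral argument for a bilinear form, and it does not extend to three functions. The proof of Theorem~\ref{thm:linear} needs the linear form as its source of randomness. We have therefore not been able to settle the following.

\begin{question}\label{q:three}
Does Theorem~\ref{thm:main} hold for three or more pairwise non-proportional irreducible quadratic forms? In particular, does $\lambda\big((m^2+n^2)(m^2+2n^2)(m^2+3n^2)\big)$ have mean zero?
\end{question}

By the arguments of Section~\ref{sec:applications}, a positive answer to the first part would resolve Question~\ref{q:FH} for every form.

The ergodic theorem along $\Omega(m^2+n^2)$ in \cite{DLMS} suggests a dynamical strengthening of Corollary~\ref{cor:omega}.

\begin{question}
Let $(X,T)$ be uniquely ergodic with invariant measure $\mu$, and let $Q_1,Q_2$ be as in Theorem~\ref{thm:main}. Is it true that
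\[
\E_{1\le m,n\le N}F\big(T^{\Omega(Q_1(m,n)Q_2(m,n))}x\big)\longrightarrow\int_XF\,d\mu
\]
for all $F\in C(X)$ and $x\in X$?
\end{question}

\appendix

\section{Some estimates}\label{app:estimates}

\begin{lemma}\label{lem:jacobian}
Let $\Phi\colon\R^6\to\R^4$ be a polynomial map with integer coefficients whose differential has rank $4$ somewhere, and let $\mathcal K\subset\R^6$ be compact. There is $\delta=\delta(\Phi)\in(0,1/2]$ such that, for all $q\in\N$ and all measurable $\phi\colon\R^4\times(\Z/q\Z)^4\to[0,1]$,
\[
\int_{\mathcal K\times(\Z/q\Z)^6}\phi\circ\Phi\ll q^{\delta/4}\Big(\int_{\Phi(\mathcal K)\times(\Z/q\Z)^4}\phi^2\Big)^\delta.
\]
Here the finite factors carry the uniform probability measure.
\end{lemma}

\begin{proof}
Let $j$ be a non-zero $4\times4$ minor of the differential, and let $r$ be the number of prime divisors of $q$. We work on $\mathcal K\times\prod_{\ell\mid q}\Z_\ell^6$ and put $\mathcal J=|j|\prod_{\ell\mid q}|j|_\ell$.

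Freeze the two variables that do not correspond to columns of the minor. By B\'ezout's theorem, over $\R$ and over each $\Q_\ell$ a point has $O(1)$ preimages with $j\ne0$. The change of variables formula then gives
\[
\int(\phi\circ\Phi)^2\mathcal J\le C^{r+1}\int\phi^2.
\]

For small $s>0$, the integrals of $|j|^{-s}$ over $\mathcal K$ and of $|j|_\ell^{-s}$ over $\Z_\ell^6$ are bounded uniformly in $\ell$. Indeed, let $h$ be a polynomial of degree at most $1/(2s)$ in one variable, with leading coefficient $a$. Factoring it over an algebraic closure and using H\"older's inequality gives $\int|h|^{-s}\ll|a|^{-s}$. Induction on the number of variables proves the assertion. Thus $\int\mathcal J^{-s}\le C^{r+1}$.

With $\delta=s/(1+s)$, H\"older's inequality gives
\[
\int\phi\circ\Phi\le\int(\phi\circ\Phi)^{2\delta}\le\Big(\int(\phi\circ\Phi)^2\mathcal J\Big)^\delta\Big(\int\mathcal J^{-s}\Big)^{1-\delta}.
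\]
Finally, $C^r\ll q^{\delta/4}$.
\end{proof}

The next lemma is the usual quasirandomness bound; compare \cite{SX,Gowers}.

\begin{lemma}\label{lem:quasirandom}
Let $u,u'$ be functions from the primitive vectors modulo $q$ to a Hilbert space. Suppose that $u$ has average zero on every class modulo every proper divisor of $q$. Then
\[
\E_{g\in GL_2(\Z/q\Z)}|\langle u\circ g,u'\rangle|^2\le\frac{\|u\|^2\|u'\|^2}{\varphi(q)}.
\]
\end{lemma}

\begin{proof}
We claim that, in the space of functions with this vanishing property, every irreducible subrepresentation has dimension at least $\varphi(q)$. By the Chinese remainder theorem we may take $q=p^a$. Let $\upsilon=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. The conjugates of $\upsilon^{p^{a-1}}$ generate a group that acts transitively on the primitive vectors in each class modulo $p^{a-1}$. So $\upsilon^{p^{a-1}}$ acts non-trivially on the subrepresentation, and some primitive $q$th root of unity is an eigenvalue of $\upsilon$. Conjugation by diagonal matrices shows that all $\varphi(q)$ of them are eigenvalues, which proves the claim.

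The positive operator $v\mapsto\E_g\langle v,u\circ g\rangle\,u\circ g$ commutes with the group and has trace $\|u\|^2$. Its non-zero eigenvalues have multiplicity at least $\varphi(q)$, so its norm is at most $\|u\|^2/\varphi(q)$.
\end{proof}

\section{A counterexample for factors of degree at least three}\label{app:counter}

We prove Theorem~\ref{thm:FH}(ii). The idea of altering $f$ on very large prime factors appears, for polynomials in one variable, in Klurman's work \cite{Klurman}. Large prime factors of forms were studied by Greaves \cite{Greaves}. The version we need follows from Chebyshev's method.

\begin{lemma}\label{lem:largeprime}
Let $R$ be an irreducible form of degree $d\ge3$. For large $N$, at least $N^2/5$ points $y\in\{1,\dots,N\}^2$ are such that $R(y)$ has a prime factor exceeding $z=N^2/\log N$.
\end{lemma}

\begin{proof}
Choose a constant $j_0$ such that at least $0.9N^2$ of the points have the form $y=jy'$ with $y'\in V$ and $j\le j_0$. The sum of $\log|R(y')|$ over these points is at least $(0.9d-o(1))N^2\log N$. We estimate the contribution of the primes $p\le z$.

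If $p\mid R(y')$, then $y$ lies in one of the at most $O(1)$ lattices of index $p$ on which $R$ vanishes modulo $p$. By the prime ideal theorem, the number of these lattices is $1$ on average over $p$. A shortest vector $v$ of such a lattice satisfies $|v|\ll\sqrt z$ and $p\mid R(v)\ne0$. By \ref{L4}, the first powers of these primes contribute at most
\[
(1+o(1))N^2\log z+O\Big(z+N\log N\sum_{0<|v|\ll\sqrt z}\frac1{|v|}\Big)=(2+o(1))N^2\log N.
\]
If $p^a\mid R(y')$ with $a\ge2$, then $y'$ lies in one of $O(1)$ lattices of index $p^a$, and $a\ll\log N/\log p$. By \ref{L3}, these powers contribute
\[
\ll\sum_{p\le z}\Big(\log N+\frac{N^2\log p}{p^2}\Big)\ll N^2.
\]
The primes above $z$ thus contribute at least $(0.9d-2-o(1))N^2\log N$. Each point accounts for at most $d\log N+O(1)$, and $0.9-2/d>1/5$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:FH}(ii)]
Let $R$ be an irreducible factor of $P$ of degree at least three. Let $\cS_N$ be the set of primes above $N^2/\log N$ that divide $R(y)$ for some $y\in\{1,\dots,N\}^2$. Then $|\cS_N|\ll N^2$. Splitting at $N^2\log N$ and using Mertens' theorem, we get $\sum_{p\in\cS_N}1/p=o(1)$.

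Choose a rapidly increasing sequence $N_1<N_1'<N_2<N_2'<\cdots$, and let $f$ be the indicator of the integers with no prime factor in $\bigcup_j\cS_{N_j}$. This function is completely multiplicative. By Lemma~\ref{lem:largeprime}, the average of $f\circ P$ at $N_j$ is at most $4/5$.

For large $p$, the points with $p\mid P(y)$ have density at most $\deg(P)/p$. We may arrange that these densities sum to less than $1/20$ over $\bigcup_j\cS_{N_j}$. Take $N_j'$ so large that, for at least nine tenths of the points $y\in\{1,\dots,N_j'\}^2$, the value $P(y)$ has no prime factor in $\cS_{N_1}\cup\dots\cup\cS_{N_j}$. Then take $N_{j+1}$ so large that the primes in all later sets exceed these values in size. The average of $f\circ P$ at $N_j'$ is then at least $9/10$, so the averages do not converge.
\end{proof}

\end{document}
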